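\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)},itemsep=3pt,topsep=3pt}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{R\Gamma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\git}{/\!/}

\title{Closed Double Cosets in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

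\begin{document}

\begin{abstract}
Let $G$ be a connected reductive algebraic group over an algebraically closed field of characteristic $p \ge 0$, and let $H$ and $K$ be reductive subgroups. Luna proved in 1972 that when $p = 0$, a general $(H,K)$-double coset is closed in $G$. We prove this for every $p$, with no assumption of complete reducibility or separability. In particular a dense double coset exists only if $G = HK$, which removes the hypothesis on $H$ and $K$ from a theorem of Brundan. The main step is to show that an affine variety acted on by a reductive group has the same \'etale cohomology as any closed invariant subset containing all the closed orbits. Further corollaries concern exceptional groups, restrictions of stable actions, orthogonal modules, and the effect of twisting $H$ and $K$ by cocycles.
\end{abstract}

\maketitle

\setlength{\parskip}{4pt}

\section{Introduction and results} \label{sec:intro}

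Let $G$ be a connected reductive algebraic group over an algebraically closed field $k$ of characteristic $p \ge 0$. The relative positions of two closed subgroups $H$ and $K$ are recorded by the double cosets $HgK$. A basic problem in the subgroup structure of $G$ is to decide when there is a single double coset, when there are finitely many, and when one of them is dense; see the survey \cite{Seitz}. The Bruhat decomposition shows that the first condition is in general much stronger than the other two.

For reductive subgroups in characteristic zero, the three conditions coincide. This follows from a theorem of Luna \cite{Luna}: if $H$ and $K$ are reductive, then the union of the closed double cosets contains a dense open subset of $G$. Luna's argument uses nondegenerate invariant bilinear forms on tangent spaces, together with the complete reducibility of representations of reductive groups. In positive characteristic both tools are lost, and orbit maps can be inseparable.

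Substantial partial results are known when $p > 0$. Liebeck, Saxl and Seitz \cite{LSS} determined the maximal factorisations of simple algebraic groups, and found some with no counterpart in characteristic zero. In a series of three papers \cite{Brundan1,Brundan2,Brundan3}, Brundan proved that a dense double coset forces $G = HK$, provided that the reductive subgroups $H$ and $K$ satisfy a technical condition. In essence, each must be reached from $G$ by repeatedly passing to a Levi subgroup or to a reductive maximal connected subgroup. His proof is an induction along such chains, and rests on a case-by-case study of maximal subgroups. More recently Bate, Geranios and Martin \cite{BGM} took up the question of when the closed double cosets are dense, and related it to the reductivity of generic stabilisers. To our knowledge, both Luna's theorem and its consequence for dense double cosets have remained open for arbitrary reductive subgroups.

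The subgroups missed by the inductive approach come from the failure of complete reducibility. A subgroup is \emph{$G$-completely reducible} ($G$-cr) if it lies in a Levi factor of every parabolic subgroup containing it. When $p > 0$, reductive subgroups can be non-$G$-cr. They can occur in infinite families, and they can even be maximal among proper connected reductive subgroups. Litterick and Thomas \cite{LT} classify the non-$G$-cr semisimple subgroups of exceptional groups whose simple factors have rank at least $3$, and both phenomena appear there. For classical groups no such classification can be expected.

Our main result is that Luna's theorem holds without restriction.

\begin{maintheorem} \label{thm:main}
Let $G$ be a connected reductive algebraic group over an algebraically closed field of any characteristic, and let $H$ and $K$ be reductive subgroups of $G$, not necessarily connected. Then there is a non-zero function $f \in k[G]^{H \times K}$ such that, whenever $f(g) \neq 0$, the double coset $HgK$ is closed in $G$ and the subgroup $H \cap gKg^{-1}$ is reductive.
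\end{maintheorem}

The proof uses no classification. In outline it resembles the method by which non-$G$-cr subgroups are enumerated in \cite{LT}, following Stewart \cite{Stewart}. There, a subgroup is placed in a parabolic subgroup $P = QL$ and compared with its image in $L$. The subgroups with a given image are described by cocycles with values in $Q$, and these are rescaled by the centre of $L$. We organise the non-closed orbits of an arbitrary action in a similar way. Instead of listing the points with a given limit, we use a torus action to show that they contribute nothing to cohomology. Section~\ref{sec:strategy} gives more detail.

Call an action on an irreducible affine variety \emph{stable} if the union of the closed orbits contains a dense open set. Write $\HH^i$ for \'etale cohomology with coefficients in $\mathbb{Z}/\ell$, where $\ell \neq p$ is a prime.

\begin{maintheorem} \label{thm:cohom}
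Let a reductive group $M$ act on an affine variety $X$.
\begin{enumerate}
\item If $Y$ is a closed $M$-invariant subset of $X$ containing every closed orbit, then restriction $\HH^i(X) \to \HH^i(Y)$ is an isomorphism for all $i$. \label{cohom-i}
\item If $X$ is irreducible and $\HH^{\dim X}(X) \neq 0$, then the action is stable. \label{cohom-ii}
\end{enumerate}
\end{maintheorem}

Over $\mathbb{C}$, part \ref{cohom-i} follows from the retraction of $X$ onto its Kempf--Ness set, due to Neeman \cite{Neeman}; see also \cite{Schwarz}. Kinjo \cite{Kinjo} proves related sheaf-theoretic results for good moduli spaces, where closed points have linearly reductive stabilisers. Neither approach covers reductive groups in positive characteristic. We use instead the instability theory of Kempf, Hesselink, Kirwan and Ness \cite{Kempf,Hesselink,Kirwan,Ness}, together with Braden's hyperbolic localisation theorem \cite{Braden,Richarz}. The comparison of top-degree cohomology with the vanishing theorem for affine varieties, which leads from \ref{cohom-i} to Theorem~\ref{thm:main}, is familiar from proofs of Matsushima's criterion \cite{Borel}.

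Our first corollary extends Brundan's theorem to all reductive subgroups, and gives a uniform proof of the known cases.

\begin{maincorollary} \label{cor:dense}
With $G$, $H$ and $K$ as in Theorem~\ref{thm:main}, the following are equivalent:
\begin{enumerate}
\item $G = HK$;
\item there are finitely many $(H,K)$-double cosets in $G$;
\item some $(H,K)$-double coset is dense in $G$;
\item $k[G]^{H \times K} = k$;
\item exactly one $(H,K)$-double coset is closed in $G$.
\end{enumerate}
\end{maincorollary}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear. Condition (iv) implies (v) because closed orbits exist and are separated by invariants (Lemma~\ref{lem:git}). If (v) holds, then by Theorem~\ref{thm:main} the closed double coset is dense. It is therefore all of $G$, which gives (i).

By \cite[Theorem A]{LSS}, a simple group of exceptional type is a product of two proper closed subgroups only if $(G,p)$ is $(G_2,3)$ or $(F_4,2)$. The next statement is thus immediate. It applies to the subgroups listed in \cite{LT}, and equally to non-$G$-cr subgroups with factors of small rank.

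\begin{maincorollary} \label{cor:exceptional}
Let $G$ be simple of exceptional type, with $(G,p) \neq (G_2,3)$, $(F_4,2)$. If $H$ and $K$ are proper reductive subgroups of $G$, then no $(H,K)$-double coset is dense in $G$.
\end{maincorollary}

Theorem~\ref{thm:main} also applies to actions which are not transitive. In characteristic zero the following is a well-known consequence of Luna's theorem, cf.\ \cite{Vinberg}.

\begin{maincorollary} \label{cor:restrict}
If a reductive group $M$ acts stably on an irreducible affine variety $X$, then so does every reductive subgroup of $M$.
\end{maincorollary}

For instance, let $q$ be a quadratic form on a vector space $V$, with nondegenerate polar form. Then $\SO(V)$ acts stably on $V$: if $\dim V \ge 2$ then each quadric $q = c$ with $c \neq 0$ is a single orbit, and otherwise the group is trivial. Stability depends only on the identity component of the acting group, so we obtain another result of \cite{Luna} in all characteristics.

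\begin{maincorollary} \label{cor:orthogonal}
Let $V$ be a module for a reductive group $H$. If $H$ preserves a quadratic form on $V$ with nondegenerate polar form, then $H$ acts stably on $V$. In particular, $H$ acts stably on $U \oplus U^{*}$ for every $H$-module $U$.
\end{maincorollary}

\begin{remark}
The condition on the polar form is needed. When $p = 2$, the determinant is an invariant quadratic form on the Lie algebra of $\SL_2$, and it defines a smooth conic. However, every element of this Lie algebra is the sum of a scalar and a nilpotent matrix, so only the scalars have closed orbits. In Theorem~\ref{thm:main} it is also essential that $G$ is reductive, as one sees by taking $G$ to be a Borel subgroup of $\SL_2$ and $H = K$ a maximal torus.
\end{remark}

Finally we return to non-$G$-cr subgroups. Write $s(H,K)$ for the least dimension of $H \cap gKg^{-1}$ as $g$ runs over $G$. This value is attained on a dense open set.

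\begin{maincorollary} \label{cor:levi}
Let $G$, $H$ and $K$ be as in Theorem~\ref{thm:main}. Suppose that $H \le P_1$ and $K \le P_2$ for parabolic subgroups $P_1$ and $P_2$ of $G$, and let $H_0$ and $K_0$ be the images of $H$ and $K$ under projection to Levi factors of $P_1$ and $P_2$. Then $s(H,K) = s(H_0,K_0)$. Moreover, $G = HK$ if and only if $G = H_0K_0$.
\end{maincorollary}

If $P_1$ and $P_2$ are chosen minimal then $H_0$ and $K_0$ are $G$-cr. So questions about factorisations and generic intersection dimensions reduce to $G$-cr subgroups. For example, when $p = 2$ the infinitely many classes of non-$G$-cr subgroups $D_4 < E_7$ described in \cite{LSS,LT} all have the same Levi image. They therefore all give the same value of $s(D_4,K)$, for any reductive $K$.

\subsection*{Layout of the paper}
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:prelim} describes our strategy and states the results we quote. Section~\ref{sec:strata} sorts points according to their parabolic subgroups and their limits. Theorem~\ref{thm:cohom} is proved in Section~\ref{sec:cohom}, Theorem~\ref{thm:main} and Corollary~\ref{cor:restrict} in Section~\ref{sec:cosets}, and Corollary~\ref{cor:levi} in Section~\ref{sec:twist}.

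\section{Notation} \label{sec:notation}

\subsection{Groups and varieties.}
Varieties are reduced, possibly reducible, and identified with their $k$-points. Algebraic groups are linear and subgroups are closed. Stabilisers and intersections carry their reduced structure. A group $M$ is \emph{reductive} if its identity component $M^{\circ}$ has trivial unipotent radical. An $M$-orbit is a finite union of translates of one $M^{\circ}$-orbit, and it is closed precisely when that $M^{\circ}$-orbit is closed.

Modules are rational and finite-dimensional, and $\PP(V)$ is the variety of lines in $V$. If a reductive group $M$ acts on an affine variety $X$, then $X \git M$ is the affine variety with coordinate ring $k[X]^M$. The group $H \times K$ acts on $G$ by $(a,b) \cdot g = agb^{-1}$, and the stabiliser of $g$ is isomorphic to $H \cap gKg^{-1}$.

\subsection{Cocharacters and parabolic subgroups.}
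Let $M$ be connected and reductive, with a fixed maximal torus $T$ and a Borel subgroup containing it. A \emph{rational cocharacter} of $M$ is a formal quotient $\lambda/n$ of a cocharacter by a positive integer; its image is that of $\lambda$. Each rational cocharacter is conjugate to a unique dominant element of $X_{*}(T) \otimes \QQ$. We fix a positive definite integral form on $X_{*}(T)$ which is invariant under the Weyl group. This gives a conjugation-invariant norm $\|\lambda\|$ on rational cocharacters.

A rational cocharacter $\lambda$ grades each $M$-module as $V = \bigoplus_{c \in \QQ} V_{\lambda = c}$. We write $V_{\lambda \ge c}$, $V_{\lambda > c}$ and so on for the corresponding partial sums. There is an associated parabolic subgroup $P_\lambda = Q_\lambda L_\lambda$, where $L_\lambda$ is the centraliser of the image of $\lambda$, and $\lambda$ has positive weights on the Lie algebra of the unipotent radical $Q_\lambda$. The group $P_\lambda$ preserves each $V_{\lambda \ge c}$.

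\subsection{\'Etale cohomology.}
Put $\Lambda = \mathbb{Z}/\ell$, so that $\HH^i(X) = \HH^i_{\textup{\'et}}(X,\Lambda)$. A \emph{complex} on $X$ is an object of the bounded derived category of constructible sheaves of $\Lambda$-modules. We write $\mathbb{D}$ for Verdier duality. If $Z \subseteq X$ is locally closed, then $\RG_c(Z,\cK)$ means the compactly supported cohomology of the ordinary restriction of $\cK$ to $Z$. We use proper base change, duality and the long exact sequences for open and closed subsets as in \cite{SGA,Milne}.

\section{Preliminary Results} \label{sec:prelim}

\subsection{A strategy for handling non-closed orbits} \label{sec:strategy}

For comparison, we first recall the method of \cite[\S 3]{LT}, in geometric terms. Let $F$ be a free group of rank $n$, so that $G^n$ is the variety of homomorphisms $F \to G$. The closed conjugacy classes are those of homomorphisms with $G$-cr image \cite{BMR}. Any other homomorphism $\rho$ has image in a proper parabolic subgroup $P_\lambda$, and its projection to $L_\lambda$ is $\rho_0 = \lim_{t \to 0} \lambda(t) \cdot \rho$. The homomorphisms with this limit are the maps $\gamma\rho_0$, where $\gamma$ lies in the set of cocycles $Z^1(F,Q_\lambda)$. The central torus $\lambda(\Gm)$ of $L_\lambda$ acts on these cocycles, with positive weights on every level of $Q_\lambda$. An enumeration thus has three stages: choose a parabolic subgroup, choose a limit, and study the fibre over that limit together with its torus action.

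Our argument has three analogous stages for the pair $(X,Y)$ of Theorem~\ref{thm:cohom}. We note two differences. Firstly, each point must be counted once only, so we use Kempf's optimal parabolic subgroup in place of a minimal one. Secondly, we record the direction from which a point approaches $Y$, by working in the product of a module and a projective space. The fibres can be as complicated as the sets of cocycles above, but we never need to describe them. Hyperbolic localisation replaces the points flowing into a fixed locus by those flowing out of it, and we shall see that no point of $X \setminus Y$ is of the latter kind.

\subsection{Invariants and closed orbits} \label{sec:git}

Parts (i)--(iii) below are standard consequences of Haboush's theorem \cite{Haboush}, for which see \cite[Ch.\ 3]{Newstead}. Part (iv) is Matsushima's criterion, which holds in every characteristic \cite{Richardson,Borel}.

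\begin{lemma} \label{lem:git}
Let a reductive group $M$ act on an affine variety $X$.
\begin{enumerate}
\item The algebra $k[X]^M$ is finitely generated. The morphism $X \to X \git M$ is surjective, and each fibre contains exactly one closed orbit.
\item If $Z_0$ and $Z_1$ are disjoint closed invariant subsets, then some $f \in k[X]^M$ equals $0$ on $Z_0$ and $1$ on $Z_1$.
\item If $Z$ is a closed invariant subset, then each element of $k[Z]^M$ has a positive power which extends to an element of $k[X]^M$.
\item If $M \cdot x$ is closed then the stabiliser of $x$ is reductive.
\end{enumerate}
\end{lemma}

The next lemma is also well known.

\begin{lemma} \label{lem:stable}
Let a reductive group $M$ act on an irreducible affine variety $X$, and let $e$ be the largest dimension of an orbit. Suppose that the union of the closed orbits is dense. Then there is a non-zero $f \in k[X]^M$ such that $M \cdot x$ is closed of dimension $e$ whenever $f(x) \neq 0$. In particular the action is stable, and $\dim X \git M = \dim X - e$.
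\end{lemma}

\begin{proof}
The union $Z$ of the orbits of dimension less than $e$ is a proper closed invariant subset. By hypothesis some closed orbit is disjoint from $Z$, so Lemma~\ref{lem:git}(ii) gives a non-zero invariant $f$ vanishing on $Z$. Suppose that $f(x) \neq 0$. Then $f$ is a non-zero constant on $\overline{M \cdot x}$, so this closure misses $Z$. Any orbit in the boundary of $M \cdot x$ would lie in $Z$. Hence $M \cdot x$ is closed, of dimension $e$. By Lemma~\ref{lem:git}(i), the fibres of $X \to X \git M$ over the set $f \neq 0$ are single orbits, and the dimension formula follows.
\end{proof}

\subsection{Optimal cocharacters} \label{sec:kempf}

From here until the end of Section~\ref{sec:strata}, let $M$ be connected and reductive, let $U$ and $V \neq 0$ be $M$-modules, and put
\[ \Pi = U \times \PP(V). \]
A rational cocharacter $\lambda$ is \emph{admissible} for the point $a = (u,[v])$ of $\Pi$ if
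\[ u \in U_{\lambda \ge 0} \quad \text{and} \quad v \in V_{\lambda \ge 1}. \]
We call $a$ \emph{null} if it has an admissible rational cocharacter. An admissible rational cocharacter of least norm is called \emph{optimal} for $a$.

\begin{theorem}[{Kempf \cite[Theorems 1.4 and 3.4]{Kempf}}] \label{thm:kempf} \leavevmode
\begin{enumerate}
\item Let $X$ be an affine $M$-variety and let $x \in X$. If a closed invariant subset $Y$ meets $\overline{M \cdot x}$, then there is a cocharacter $\lambda$ such that $\lim_{t \to 0} \lambda(t) \cdot x$ exists and lies in $Y$.
\item Every null point $a \in \Pi$ has an optimal rational cocharacter. Those optimal for $a$ all define the same parabolic subgroup $P(a)$, and are conjugate under $P(a)$. Each maximal torus of $P(a)$ contains the image of one of them.
\end{enumerate}
\end{theorem}

Part (ii) is Kempf's theorem for the point $(u,v)$ of $U \times V$ and the closed subset $U \times \{0\}$. Kempf maximises $m(\lambda)/\|\lambda\|$ over the non-trivial cocharacters along which $(u,v)$ has a limit, where $m(\lambda)$ is the least weight of $\lambda$ occurring in $v$. Our normalisation replaces $\lambda$ by $\lambda/m(\lambda)$.

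Clearly $P(g \cdot a) = gP(a)g^{-1}$ for $g \in M$. As parabolic subgroups are self-normalising, the stabiliser of $a$ lies in $P(a)$.

\subsection{Hyperbolic localisation} \label{sec:braden}

Let $\lambda$ be a cocharacter of $M$, let $m$ be an integer, and define
\begin{align*}
\Pi^{0}_{\lambda,m} &= U_{\lambda = 0} \times \PP(V_{\lambda = m}), \\
\Pi^{+}_{\lambda,m} &= U_{\lambda \ge 0} \times \bigl(\PP(V_{\lambda \ge m}) \setminus \PP(V_{\lambda > m})\bigr), \\
\Pi^{-}_{\lambda,m} &= U_{\lambda \le 0} \times \bigl(\PP(V_{\lambda \le m}) \setminus \PP(V_{\lambda < m})\bigr).
\end{align*}
When it is non-empty, $\Pi^0_{\lambda,m}$ is a connected component of the fixed locus of $\lambda$. The sets $\Pi^{+}_{\lambda,m}$ and $\Pi^{-}_{\lambda,m}$ consist of the points $a$ for which $\lambda(t) \cdot a$ has a limit in this component as $t \to 0$ and as $t \to \infty$, respectively. Let $i^{\pm} \colon \Pi^{\pm}_{\lambda,m} \to \Pi$ be the inclusions and let $q^{\pm} \colon \Pi^{\pm}_{\lambda,m} \to \Pi^{0}_{\lambda,m}$ be the limit maps.

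Call a complex on $\Pi$ \emph{$\lambda$-equivariant} if its pull-backs under the action map and the projection $\Gm \times \Pi \to \Pi$ are isomorphic. The following is a case of Braden's theorem \cite[Theorem 1]{Braden}. A proof for \'etale sheaves over an arbitrary base is given by Richarz \cite[Theorem B]{Richarz}.

\begin{theorem} \label{thm:braden}
If $\cK$ is a $\lambda$-equivariant complex on $\Pi$, then
\[ Rq^{+}_{!}\,(i^{+})^{*}\cK \;\cong\; Rq^{-}_{*}\,(i^{-})^{!}\cK. \]
\end{theorem}

\section{Parabolic subgroups and limits} \label{sec:strata}

We now carry out the first two stages of Section~\ref{sec:strategy}. The outcome is a version of the stratification of Hesselink, Kirwan and Ness \cite{Hesselink,Kirwan,Ness}. We include the proofs, since we need it in all characteristics and $\Pi$ is in general neither affine nor projective.

Let $\Delta$ be the set of dominant elements of $X_{*}(T) \otimes \QQ$ which are optimal for some point of $\Pi$. This set is finite. Indeed, suppose $\delta \in \Delta$ is optimal for $(u,[v])$. The elements of $X_{*}(T) \otimes \QQ$ admissible for this point form a convex set, which depends only on the sets of $T$-weights occurring in $u$ and in $v$. There are finitely many such convex sets, and $\delta$ is the unique element of least norm in one of them.

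Write $\Delta = \{\delta_1,\ldots,\delta_r\}$ with $\|\delta_1\| \le \cdots \le \|\delta_r\|$. For $\delta \in \Delta$, let
\[ A_\delta = U_{\delta \ge 0} \times \PP(V_{\delta \ge 1}) \]
be the set of points for which $\delta$ is admissible. It is closed and $P_\delta$-invariant. Let $A_\delta^{\circ}$ be the set of points for which $\delta$ is optimal, and put
\[ S_\delta = M \cdot A_\delta^{\circ}, \qquad N_i = S_{\delta_1} \cup \cdots \cup S_{\delta_i}, \qquad N_0 = \varnothing. \]
By Theorem~\ref{thm:kempf}(ii), each null point lies in exactly one set $S_\delta$. In particular $N_r$ is the set of all null points.

\begin{lemma} \label{lem:strata}
Let $1 \le i \le r$ and $\delta = \delta_i$.
\begin{enumerate}
\item The set $N_i$ is closed in $\Pi$.
\item We have $A_\delta^{\circ} = A_\delta \cap S_\delta = A_\delta \setminus N_{i-1}$. This is a $P_\delta$-invariant open subset of $A_\delta$.
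\item The action map $\mu \colon M \times^{P_\delta} A_\delta^{\circ} \to S_\delta$ is proper and bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a \in A_\delta$. If $\delta$ is not optimal for $a$, then the optimal rational cocharacters of $a$ have norm less than $\|\delta\|$, so $a \in N_{i-1}$. Since $S_\delta$ is disjoint from $N_{i-1}$, this proves the equalities in (ii). It also shows that
\[ N_i = M \cdot A_{\delta_1} \cup \cdots \cup M \cdot A_{\delta_i}. \]
As $M/P_\delta$ is complete, the action map $M \times^{P_\delta} A_\delta \to \Pi$ is proper. So each set $M \cdot A_{\delta_j}$ is closed, which gives (i) and the rest of (ii).

By (ii), the inverse image of $S_\delta$ in $M \times^{P_\delta} A_\delta$ is $M \times^{P_\delta} A_\delta^{\circ}$. Thus $\mu$ is proper, and it is surjective by definition. Suppose that $g \cdot a = g' \cdot a'$ with $a, a' \in A_\delta^{\circ}$. Then
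\[ gP_\delta g^{-1} = P(g \cdot a) = P(g' \cdot a') = g'P_\delta (g')^{-1}. \]
Hence $g^{-1}g' \in P_\delta$, and $\mu$ is injective.
\end{proof}

We make no claim that $\mu$ is separable; this will not matter for \'etale cohomology.

Given $\delta \in \Delta$, choose a positive integer $m$ such that $\lambda = m\delta$ is a cocharacter. Then
\[ A_\delta^{\circ} \subseteq \Pi^{+}_{\lambda,m} \subseteq A_\delta. \]
For the first inclusion, note that if $v \in V_{\delta > 1}$ then $(1-\varepsilon)\delta$ is still admissible for small rational $\varepsilon > 0$. The next lemma shows that optimality can be read off from the limit.

\begin{lemma} \label{lem:limit}
With this notation, put $Z_\delta = \Pi^{0}_{\lambda,m} \cap A_\delta^{\circ}$. Then $Z_\delta$ is open in $\Pi^{0}_{\lambda,m}$, and $A_\delta^{\circ} = (q^{+})^{-1}(Z_\delta)$.
\end{lemma}

\begin{proof}
Openness follows from Lemma~\ref{lem:strata}(ii). Write $\delta = \delta_i$. Let $a = (u,[v]) \in \Pi^{+}_{\lambda,m}$, and let $z = q^{+}(a)$. Thus $z = (u_0,[v_1])$, where $u_0$ and $v_1$ are the components of $u$ and $v$ in $U_{\delta = 0}$ and $V_{\delta = 1}$. Both $a$ and $z$ lie in $A_\delta$.

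If $\delta$ is not optimal for $a$, then $a \in N_{i-1}$. This set is closed and $M$-invariant, so it contains $z$. Hence $\delta$ is not optimal for $z$.

Conversely, suppose that $\delta$ is not optimal for $z$. The image of $\delta$ fixes $z$, so it lies in a maximal torus $T'$ of $P(z)$. By Theorem~\ref{thm:kempf}(ii) there is a rational cocharacter $\nu$ of $T'$ which is optimal for $z$, and then $\|\nu\| < \|\delta\|$.

Let $\chi$ be a $T'$-weight occurring in $u$. Either $\langle \chi,\delta \rangle > 0$, or $\langle \chi,\delta \rangle = 0$. In the second case $\chi$ occurs in $u_0$, so $\langle \chi,\nu \rangle \ge 0$. Similarly, a $T'$-weight $\chi$ occurring in $v$ satisfies either $\langle \chi,\delta \rangle > 1$, or both $\langle \chi,\delta \rangle = 1$ and $\langle \chi,\nu \rangle \ge 1$. It follows that $(1-\varepsilon)\delta + \varepsilon\nu$ is admissible for $a$ when $\varepsilon > 0$ is rational and small. Its norm is less than $\|\delta\|$, so $\delta$ is not optimal for $a$.
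\end{proof}

\section{Cohomology and closed orbits} \label{sec:cohom}

In this section we prove Theorem~\ref{thm:cohom}. Since $M$ and $M^{\circ}$ have the same union of closed orbits, we may assume that $M$ is connected.

\subsection{A vanishing result}

The following is the third stage of our strategy. We keep the notation of Section~\ref{sec:strata}.

\begin{proposition} \label{prop:vanish}
Let $\iota \colon \Omega \to \Pi$ be the inclusion of a locally closed $M$-invariant subset. Suppose that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item every point of $\Omega$ is null;
\item $\Omega \cap \Pi^{-}_{\lambda,m} = \varnothing$ for every cocharacter $\lambda$ of $M$ and every integer $m > 0$.
\end{enumerate}
Then $\RG(\Pi,\iota_{!}\Lambda) = 0$.
\end{proposition}

\begin{proof}
Put $\cF = \iota_{!}\Lambda$ and $\cK = \mathbb{D}\cF$. By duality, $\RG(\Pi,\cF)$ is dual to $\RG_c(\Pi,\cK)$, so it suffices to show that the latter vanishes. The complex $\cK$ is supported on the closure of $\Omega$. By (a) and Lemma~\ref{lem:strata}(i), this closure lies in $N_r$. Using the long exact sequences for the closed subsets $N_{i-1} \subseteq N_i$, we are reduced to proving that
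\begin{equation} \label{eq:stratum}
\RG_c(S_\delta,\cK) = 0 \quad \text{for all } \delta \in \Delta.
\end{equation}

Fix $\delta$, and take $\lambda = m\delta$ as in Lemma~\ref{lem:limit}. Since $\Omega$ is $M$-invariant, $\cF$ is $\lambda$-equivariant. The action map and the projection $\Gm \times \Pi \to \Pi$ are smooth of the same relative dimension, so $\cK$ is also $\lambda$-equivariant. By (b) we have $(i^{-})^{*}\cF = 0$, and therefore
\[ (i^{-})^{!}\cK \cong \mathbb{D}\bigl((i^{-})^{*}\cF\bigr) = 0. \]
Theorem~\ref{thm:braden} now gives $Rq^{+}_{!}(i^{+})^{*}\cK = 0$. By Lemma~\ref{lem:limit} and proper base change,
\begin{equation} \label{eq:fibre}
\RG_c(A_\delta^{\circ},\cK) \cong \RG_c\bigl(Z_\delta,\, Rq^{+}_{!}(i^{+})^{*}\cK\bigr) = 0.
\end{equation}

Let $E = M \times^{P_\delta} A_\delta^{\circ}$, and let $\cK_E$ be the pull-back of $\cK$ to $E$. The map $\mu \colon E \to S_\delta$ is proper and bijective by Lemma~\ref{lem:strata}(iii). So proper base change shows that $\cK|_{S_\delta} \to R\mu_{*}\cK_E$ is an isomorphism, and hence
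\[ \RG_c(S_\delta,\cK) \cong \RG_c(E,\cK_E). \]
Let $\pi \colon E \to M/P_\delta$ be the projection. For $g \in M$, the fibre of $\pi$ over $gP_\delta$ is a copy of $A_\delta^{\circ}$, mapping to $\Pi$ by $a \mapsto g \cdot a$. The stalk of $R\pi_{!}\cK_E$ at $gP_\delta$ is therefore $\RG_c(A_\delta^{\circ},g^{*}\cK)$. Since $g$ preserves $\Omega$ we have $g^{*}\cK \cong \cK$, so this stalk vanishes by \eqref{eq:fibre}. A constructible complex with zero stalks at all $k$-points is zero. Thus $R\pi_{!}\cK_E = 0$, and \eqref{eq:stratum} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cohom}}

\ref{cohom-i} We may assume that $Y \neq X$. Let $j \colon X \setminus Y \to X$ be the inclusion. By the long exact sequence of the pair $(X,Y)$, we must show that $\RG(X,j_{!}\Lambda) = 0$.

Embed $X$ as a closed invariant subset of an $M$-module $U$. Choose a finite-dimensional $M$-submodule of $k[X]$ which generates the ideal of $Y$, and let $V$ be its dual. Evaluation gives an equivariant morphism $\phi \colon X \to V$ with $\phi^{-1}(0) = Y$. Put $\Pi = U \times \PP(V)$ and
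\[ \Omega = \bigl\{ (x,[\phi(x)]) \, : \, x \in X \setminus Y \bigr\}. \]
This is the graph of an equivariant morphism $X \setminus Y \to \PP(V)$, so it is locally closed and $M$-invariant in $\Pi$. Let $\iota \colon \Omega \to \Pi$ be the inclusion. The projection $b \colon \Pi \to U$ is proper and maps $\Omega$ isomorphically onto $X \setminus Y$. Since $X$ is closed in $U$, we obtain
\[ \RG(\Pi,\iota_{!}\Lambda) \cong \RG(U,Rb_{!}\,\iota_{!}\Lambda) \cong \RG(X,j_{!}\Lambda). \]
It remains to check the hypotheses of Proposition~\ref{prop:vanish}. Let $x \in X \setminus Y$.

The closure of $M \cdot x$ contains a closed orbit, so it meets $Y$. By Theorem~\ref{thm:kempf}(i), there is a cocharacter $\lambda$ such that $\lambda(t) \cdot x$ tends to a point of $Y$ as $t \to 0$. Then $x \in U_{\lambda \ge 0}$. Also $\lambda(t) \cdot \phi(x)$ tends to $0$, so $\phi(x) \in V_{\lambda \ge 1}$. Thus $(x,[\phi(x)])$ is null, and (a) holds.

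Now suppose that $(x,[\phi(x)]) \in \Pi^{-}_{\lambda,m}$ for some cocharacter $\lambda$ and some $m > 0$. Then $x \in U_{\lambda \le 0}$, so $\lambda(t) \cdot x$ has a limit as $t \to \infty$. This limit lies in $X$, as $X$ is closed. Applying $\phi$, we see that $\lambda(t) \cdot \phi(x)$ has a limit in $V$ as $t \to \infty$, so $\phi(x) \in V_{\lambda \le 0}$. But the definition of $\Pi^{-}_{\lambda,m}$ requires $\phi(x)$ to have a non-zero component in $V_{\lambda = m}$. This contradiction proves (b), and hence \ref{cohom-i}.

\ref{cohom-ii} Let $d = \dim X$, and let $Y$ be the closure of the union of the closed orbits. By \ref{cohom-i} we have $\HH^d(Y) \cong \HH^d(X) \neq 0$. An affine variety has no \'etale cohomology in degrees above its dimension \cite[Theorem VI.7.2]{Milne}, so $\dim Y \ge d$. As $X$ is irreducible, $Y = X$. The action is now stable by Lemma~\ref{lem:stable}. \qed

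\begin{remark}
Part \ref{cohom-i} applies to each fibre of $X \to X \git M$, and shows that the fibre has the same cohomology as its unique closed orbit. In the setting of Section~\ref{sec:strategy}, let $\rho_0$ have $G$-cr image. Then the variety of all homomorphisms which degenerate to a conjugate of $\rho_0$ has the cohomology of the single class $G \cdot \rho_0$, however many non-$G$-cr classes it contains.
\end{remark}

\section{Double cosets} \label{sec:cosets}

We shall apply Theorem~\ref{thm:cohom} to the variety $G$ itself, using the following standard fact.

\begin{lemma} \label{lem:top}
If $G$ is connected and reductive then $\HH^{\dim G}(G) \neq 0$.
\end{lemma}

\begin{proof}
Let $B$ be a Borel subgroup of $G$, let $l$ be the rank of $G$ and let $n = \dim G/B$. Then $\dim G = 2n + l$. The map $\pi \colon G \to G/B$ is locally trivial in the Zariski topology, with fibre $B \cong \Gm^{l} \times \mathbb{A}^{n}$ as a variety. Hence $R^j\pi_{*}\Lambda$ is the constant sheaf with stalk $\HH^j(\Gm^l)$. This is zero for $j > l$ and is isomorphic to $\Lambda$ for $j = l$. Since $G/B$ is smooth, connected and projective, $\HH^i(G/B)$ is zero for $i > 2n$ and is isomorphic to $\Lambda$ for $i = 2n$. In the Leray spectral sequence of $\pi$, no non-zero differential can therefore enter or leave the term of bidegree $(2n,l)$. Thus $\HH^{2n+l}(G) \cong \Lambda$.
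\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The reductive group $H \times K$ acts on the irreducible affine variety $G$. By Lemma~\ref{lem:top} and Theorem~\ref{thm:cohom}\ref{cohom-ii}, this action is stable. Lemma~\ref{lem:stable} provides a non-zero invariant $f$ such that $HgK$ is closed whenever $f(g) \neq 0$. For such $g$, the stabiliser $H \cap gKg^{-1}$ is reductive by Lemma~\ref{lem:git}(iv).
\end{proof}

The largest dimension of a double coset is $\dim H + \dim K - s(H,K)$. So Lemma~\ref{lem:stable} also gives
\begin{equation} \label{eq:dim}
\dim G \git (H \times K) = \dim G - \dim H - \dim K + s(H,K).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:restrict}]
Let $H$ be a reductive subgroup of $M$. We may assume that $M$ and $H$ are connected. Let $M \cdot x$ be a closed orbit and let $K$ be the stabiliser of $x$, which is reductive by Lemma~\ref{lem:git}(iv). The orbit map $M \to M \cdot x$ is open and surjective, and the inverse image of $Hg \cdot x$ is $HgK$. So if $HgK$ is closed in $M$, then $Hg \cdot x$ is closed in $M \cdot x$, and hence in $X$. By Theorem~\ref{thm:main}, the closed $H$-orbits contained in $M \cdot x$ have dense union in $M \cdot x$. The closed $M$-orbits have dense union in $X$, so the same holds for the closed $H$-orbits. Now apply Lemma~\ref{lem:stable}.
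\end{proof}

\section{Twisting by cocycles} \label{sec:twist}

It remains to prove Corollary~\ref{cor:levi}. Let $P_i = Q_iL_i$ $(i = 1,2)$ be the given Levi decompositions. Choose cocharacters $\lambda_i$ with $P_i = P_{\lambda_i}$ and $L_i = L_{\lambda_i}$.

For $h \in H$, write $h = \gamma(h)h_0$ with $\gamma(h) \in Q_1$ and $h_0 \in L_1$. Thus $\gamma$ is a cocycle for the action of $H$ on $Q_1$ through $H_0$. As in \cite[\S 3.4]{LT}, we rescale this cocycle by the centre of the Levi factor. For $t \neq 0$, put
\[ \rho_t(h) = \bigl(\lambda_1(t)\gamma(h)\lambda_1(t)^{-1}\bigr)h_0 = \lambda_1(t)h\lambda_1(t)^{-1}. \]
Conjugation by $\lambda_1(t)$ multiplies each root coordinate of $Q_1$ by a positive power of $t$. Hence $(t,h) \mapsto \rho_t(h)$ extends to a morphism $\mathbb{A}^1 \times H \to G$, with $\rho_0(h) = h_0$. Each $\rho_t$ is a homomorphism. Define $\sigma_t \colon K \to G$ in the same way, using $\lambda_2$.

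The groups $H_0$ and $K_0$ are reductive, being images of reductive groups. The kernel $H \cap Q_1$ of $\rho_0$ is a normal unipotent subgroup of $H$, so it is finite. Thus $\dim H_0 = \dim H$, and likewise $\dim K_0 = \dim K$.

\begin{lemma} \label{lem:family}
The varieties $G \git (H \times K)$ and $G \git (H_0 \times K_0)$ have the same dimension.
\end{lemma}

\begin{proof}
Let $H \times K$ act on $G \times \mathbb{A}^1$ by
\[ (a,b) \cdot (g,t) = \bigl(\rho_t(a)\,g\,\sigma_t(b)^{-1},\,t\bigr), \]
and let $R$ be the algebra of invariants. By Lemma~\ref{lem:git}(i), $R$ is a finitely generated domain. The coordinate $t$ is a non-zero element of $R$ and is not a unit. Hence
\[ \dim R[t^{-1}] = \dim R, \qquad \dim R/tR = \dim R - 1. \]

Over $t \neq 0$, the automorphism $(g,t) \mapsto (\lambda_1(t)^{-1}g\lambda_2(t),t)$ carries our action to the usual action of $H \times K$ on the first factor. Therefore $R[t^{-1}] \cong k[G]^{H \times K}[t,t^{-1}]$, and so $\dim G \git (H \times K) = \dim R - 1$.

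Restriction to $t = 0$ gives a homomorphism $R \to k[G]^{H_0 \times K_0}$. Its kernel is $tR$, because a function $\psi$ is invariant whenever $t\psi$ is. By Lemma~\ref{lem:git}(iii), the target is integral over the image. So $\dim G \git (H_0 \times K_0) = \dim R/tR = \dim R - 1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:levi}]
Apply \eqref{eq:dim} to the pairs $(H,K)$ and $(H_0,K_0)$. The left-hand sides agree by Lemma~\ref{lem:family}, so $s(H,K) = s(H_0,K_0)$. By Corollary~\ref{cor:dense}, $G = HK$ if and only if the irreducible variety $G \git (H \times K)$ has dimension zero, and similarly for $H_0$ and $K_0$. The second assertion therefore also follows from Lemma~\ref{lem:family}.
\end{proof}

\end{document}
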